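# Congruences in the Coherent Cohomology of Shimura Varieties at Every Prime and Level

Claude

*Autonomous unpublished manuscript*

**Abstract.** We show that torsion classes in the coherent cohomology of an arbitrary Shimura variety are congruent to holomorphic cusp forms of the same level, for every prime $p$ and every level at $p$. The result holds on integral models that we construct for all Shimura data from the Hodge–Tate filtration. It also holds on the usual models of Hodge and abelian type, with no condition on their singularities.

## 1. Introduction

### 1.1 Motivation: Lifting Torsion Classes

A cusp form of weight one modulo $p$ may fail to come from characteristic zero. Multiplication by a power of the Hasse invariant keeps its Hecke eigenvalues and moves it to a weight where it does lift.

Boxer [Box, §1.6 and Chapter 7] proved an analogue in higher dimension, for PEL Shimura varieties of type A or C with good reduction at $p$. Let $V$ be an automorphic bundle and $\omega$ the Hodge line bundle. He showed that $H^n(V^{\rm sub}/p^r)$ is a Hecke equivariant subquotient of a space $H^0(V^{\rm sub}\otimes\omega^k)$ of cusp forms in characteristic zero.

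His proof uses abelian varieties to produce Hasse invariants. It uses smoothness, together with a study of the boundary, to show that they form a regular sequence. We remove both requirements.

### 1.2 Hasse Invariants for an Arbitrary Shimura Variety

Let $S$ be a Shimura variety of dimension $d\ge1$ and neat level $K=K_pK^p$. We view it over a $p$-adic field $E$ with integer ring $R$ and uniformizer $\varpi$. Let $\omega$ be a positive automorphic line bundle in the sense of §2.1. One may always take the canonical bundle, and in Hodge type one may take the Hodge bundle.

**Theorem 1.1.** *For every Shimura datum, every $p$ and every $K_p$, the minimal compactification $S^{\min}$ has a normal projective model $\mathcal X^{\rm HT}$ over $R$, with an ample line bundle $\mathcal L$ extending a power of $\omega$, such that:*

1. *the prime to $p$ Hecke correspondences extend to finite correspondences preserving $\mathcal L$;*
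2. *$\mathcal L$ is generated by global sections which are Hecke invariant modulo $\varpi$.*

We first construct these sections locally, as Dickson invariants of the Hodge–Tate map. A semiampleness theorem of Witaszek [Wit] then shows that their powers lift to classical automorphic forms.

### 1.3 Constructing Congruences

Our main result is the following.

**Theorem 1.2.** *Let $p$ and $K_p$ be arbitrary, and let $(\mathcal X,\mathcal L)$ be one of the following models of $S^{\min}$:*

1. *for any Shimura datum, the model $\mathcal X^{\rm HT}$;*
2. *in Hodge type, the normalization of a Siegel minimal compactification (§3.3);*
3. *in abelian type, a model obtained from those in 2 by finite quotients (Definition 3.5), after enlarging $E$ and normalizing.*

*Let $\mathcal V$ be a Hecke stable lattice in $V^{\rm sub}$, and let $\mathcal F$ be a Hecke stable subquotient of $\mathcal V/p^r$. Then for all large $k$ in some arithmetic progression,*
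$$\bigoplus_n H^n(\mathcal X,\mathcal F)\quad\text{is a Hecke equivariant subquotient of}\quad H^0(\mathcal X,\mathcal V\otimes\mathcal L^k).$$
*More precisely, $R\Gamma(\mathcal X,\mathcal F)$ is represented by a bounded complex of Hecke modules the sum of whose terms is such a subquotient.*

In particular, the Hecke action on $R\Gamma(\mathcal X,\mathcal F)$ in the derived category factors through a Hecke algebra of classical cusp forms of level $K$. No nilpotent ideal is needed.

There is also a consequence which mentions no model. It includes the Shimura varieties of types $E_6$ and $E_7$.

**Corollary 1.3.** *For every Shimura variety, every $p$, and every $V$ and $n$, the space $H^n(S^{\rm tor},V^{\rm sub})$ contains a Hecke stable lattice $\Lambda$ with the following property. For each $r$, the module $\Lambda/p^r$ is a subquotient of a lattice of holomorphic cusp forms of level $K$ and weight $V\otimes\omega^k$, for arbitrarily large $k$.*

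The closest earlier results are these.

- Emerton, Reduzzi and Xiao [ERX] treated Hilbert modular varieties.
- Goldring and Koskivirta [GK], independently of Boxer, proved a factorization of the Hecke action in Hodge type, for $p>2$ and hyperspecial $K_p$. Outside the compact and PEL cases they impose two conditions at the boundary. They can also move the weight far from the walls, a refinement which we do not pursue.
- Shen and Zheng [SZ] extended that method to smooth splitting models of ramified PEL type.
- Scholze [Sch] introduced formal models and substitutes for Hasse invariants coming from the Hodge–Tate period map, in Hodge type. Pilloni and Stroh [PS] proved congruences for the coherent cohomology of these models. Theorem 1.1 is modelled on their construction, but does not use perfectoidness of the Shimura variety. For perfectoidness of general Shimura varieties at large primes, see [Par, CSP].

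The idea of trading cohomological degree for weight along a chain of Hasse invariants comes from [ERX, Box, GK]. What replaces regularity here is the following remark. If $h$ is a high enough power of a Hasse invariant, then
$$\mathcal F\longrightarrow(\mathcal F\otimes\mathcal L^{\deg h})\oplus\mathcal F/h\mathcal F,\qquad x\mapsto(hx,x),$$
is injective even when $h$ is a zero divisor. Iterating gives an acyclic resolution, at the cost of many copies of a space of cusp forms. Theorem 1.1 then lets us fit these copies into a single space.

Two limitations should be stated.

- We do not know whether Theorem 1.2 holds on every Hecke equivariant polarized model. In particular, we do not treat the canonical models of exceptional type which exist at large primes.
- Like the theorem in [Box, Chapter 7], ours concerns the minimal compactification. It applies to a toroidal model whenever the higher direct images to the minimal model vanish, as they do in Boxer's setting.

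### 1.4 Overview

Section 2 sets up Hecke models and sheaves on them. Section 3 constructs Hasse invariants on the three kinds of model. Section 4 produces the congruences. A reader interested only in Corollary 1.3 may skip §§3.3 and 3.4.

### 1.5 Notation and Conventions

Fix $\overline{\mathbf Q}_p\simeq\mathbf C$ and a Shimura datum $(G,X)$. The field $E\subset\overline{\mathbf Q}_p$ is finite over $\mathbf Q_p$, contains the reflex field and splits $G$. Its residue field is $\kappa$.

A *point* of $S$ takes values in a complete algebraically closed nonarchimedean extension $C$ of $E$. A *norm* on a vector bundle is a family of nonarchimedean norms on its fibers at all points, compatible with isometric embeddings of the fields $C$.

## 2. Shimura Varieties and Hecke Models

This section recalls what we need from characteristic zero. It then describes integral structures by means of norms.

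### 2.1 Automorphic Vector Bundles

Choose a smooth projective toroidal compactification $\pi:S^{\rm tor}\to S^{\min}$ whose boundary has strict normal crossings. Let $G^c$ be the usual central quotient of $G$, as in [DLLZ1]. A representation $W$ of $G^c$ over $E$ gives a filtered bundle $W_{\rm dR}$ on $S$.

By an *automorphic bundle* we mean the bundle $V$ attached to a representation of the Levi subgroup of $G^c$ which centralizes the Hodge cocharacter. It is a direct summand of some ${\rm gr}\,W_{\rm dR}$. We write $V^{\rm can}$ and $V^{\rm sub}$ both for its two extensions to $S^{\rm tor}$ and for their direct images on $S^{\min}$. The symbol $V^\star$ denotes either one.

For $g\in G(\mathbf A^{\infty,p})$, let $S_g$ be the Shimura variety of level $K\cap gKg^{-1}$. It has finite étale maps $[1],[g]:S_g\to S$, and there is an isomorphism $[g]^*V\simeq[1]^*V$ which respects canonical extensions. Composing with the trace gives maps on $S^{\min}$,
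$$c_g:[1]_*[g]^*V^\star\to V^\star .$$
A norm on $V$ is *Hecke invariant* if all the isomorphisms $[g]^*V\simeq[1]^*V$ are isometries.

An automorphic line bundle $\omega$ is *positive* if:

- it is the last nonzero step of the Hodge filtration of some $W_{\rm dR}$;
- its canonical extension is pulled back from an ample line bundle on $S^{\min}$, again written $\omega$.

The canonical bundle is positive: take $W=\wedge^d\,{\rm Lie}\,G^{\rm ad}$ and use [Mum, Proposition 3.4]. In Hodge type, so is the Hodge bundle.

### 2.2 The Hodge–Tate Filtration

We use the following form of the comparison theorem of Diao, Lan, Liu and Zhu. See [DLLZ1, Theorem 5.3.1] and [RC, §4.2].

**Theorem 2.1.** *Let $\mathbb W$ be the pro-Kummer étale $E$-local system on $S^{\rm tor}$ attached to $W$. Then $\mathbb W\otimes_E\widehat{\mathcal O}$ has an increasing filtration with graded pieces ${\rm gr}^jW_{\rm dR}^{\rm can}\otimes\widehat{\mathcal O}(-j)$. Over $S$ this is compatible with Hecke correspondences.*

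A $K_p$-stable lattice in $W$ gives a lattice $\mathbb W^\circ\subset\mathbb W$, which is preserved by the prime to $p$ Hecke correspondences. Taking subquotient norms, we see that **every automorphic bundle has a Hecke invariant norm**.

Suppose that $\omega={\rm Fil}^aW_{\rm dR}$ is positive. Put $\mathbb T=\mathbb W^\circ(a)$, regarded as a $\mathbf Z_p$-local system. Theorem 2.1 gives a map
$${\rm HT}:\mathbb T\to\omega\otimes\widehat{\mathcal O}$$
on $S^{\rm tor}$ whose image generates the target. The *Hodge–Tate norm* on $\omega$ is the norm whose unit ball at $x$ is the $\mathcal O_C$-span of ${\rm HT}(\mathbb T_x)$. At the boundary, stalks are taken at log geometric points.

### 2.3 Hecke Models and Hecke Sheaves

**Definition 2.2.** A *Hecke model* is a normal flat projective model $\mathcal X/R$ of $S^{\min}$, with an ample line bundle $\mathcal L$ extending some $\omega^e$, $e\geq1$, such that the norm defined by $\mathcal L$ is Hecke invariant.

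Let $\mathcal X_g$ be the normalization of $\mathcal X$ in $S_g$ along $[1]$. The section ring of $[1]^*\mathcal L$ on $\mathcal X_g$ is the ring of forms on $S_g^{\min}$ of norm at most one. Normalizing along $[g]$ gives the same ring. Taking Proj, we obtain finite maps $[1],[g]:\mathcal X_g\to\mathcal X$ and an isomorphism $[g]^*\mathcal L\simeq[1]^*\mathcal L$.

**Definition 2.3.** A *Hecke sheaf* is a coherent sheaf $\mathcal F$ on $\mathcal X$ with $\mathcal O_{\mathcal X}$-linear maps $c_g:[1]_*[g]^*\mathcal F\to\mathcal F$, one for each $g$. A *lattice* in $V^\star$ is an $R$-flat Hecke sheaf whose generic fiber is $V^\star$ with its maps $c_g$.

The functor $[1]_*[g]^*$ is right exact. Hence Hecke sheaves form an abelian category, with the usual kernels and cokernels. It is stable under the twists $\mathcal F(k)=\mathcal F\otimes\mathcal L^k$.

For a bounded below complex of Hecke sheaves, define $T_g$ to be the composite
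$$R\Gamma(\mathcal X,\mathcal F^\bullet)\to R\Gamma(\mathcal X_g,[g]^*\mathcal F^\bullet)=R\Gamma(\mathcal X,[1]_*[g]^*\mathcal F^\bullet)\xrightarrow{c_g}R\Gamma(\mathcal X,\mathcal F^\bullet),$$
where $[g]^*$ is applied termwise. This is natural in $\mathcal F^\bullet$, and gives the usual Hecke operators for automorphic bundles.

A *Hecke module* is a module over the free associative $R$-algebra on the symbols $T_g$. We need not check any relations among the $T_g$ on torsion cohomology, since they will follow from Theorem 1.2.

Let $\xi$ run over the generic points of $\mathcal X_\kappa$. Each $\mathcal O_{\mathcal X,\xi}$ is a discrete valuation ring. It therefore determines points of $S$, which we say lie *over* $\xi$.

**Lemma 2.4.** *Fix a Hecke invariant norm on $V$. Let $\Lambda_\xi$ be the module of rational sections of $V$, on the component containing $\xi$, of norm at most one over $\xi$. The sections of $V^\star$ which lie in the $\Lambda_\xi$ form a lattice $\mathcal V$.*

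*Proof.* All norms on a finite dimensional space over a complete field are equivalent. So $\Lambda_\xi$ is a finite $\mathcal O_{\mathcal X,\xi}$-module of full rank.

On a connected affine open ${\rm Spec}\,B$, embed the torsion free module $V^\star(B[1/p])$ in $B[1/p]^n$. Scale the embedding so that each $\Lambda_\xi$ lands in $B_\xi^n$. By normality $\mathcal V(B)\subset B^n$, so $\mathcal V$ is coherent.

Under either $[1]$ or $[g]$, the preimages of the points $\xi$ are exactly the generic points of the special fiber of $\mathcal X_g$. The norm is Hecke invariant and a trace is a sum over a fiber. Hence $c_g$ preserves $\mathcal V$. ∎

## 3. Generalized Hasse Invariants

We now isolate the property of a model which is used to produce congruences. We then verify it for the three kinds of model in Theorem 1.2.

### 3.1 Hasse Sequences

Given sections $f_1,\dots,f_m$ of positive powers of $\mathcal L$, put
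$$I_i=(\varpi,f_1,\dots,f_{i-1})\subset\mathcal O_{\mathcal X},\qquad \rho_i=\max(|\varpi|,\|f_1\|,\dots,\|f_{i-1}\|).$$

**Definition 3.1.** The $f_i$ form a *Hasse sequence* if $I_{m+1}=\mathcal O_{\mathcal X}$ and there is $0<\epsilon\le1$ such that, for all $i$ and $g$,
$$\|[g]^*f_i-[1]^*f_i\|\le[1]^*\rho_i^{\epsilon}\quad\text{at every point of }S_g. \tag{3.1}$$

It is important that $\epsilon$ is independent of $g$. By continuity and density, it suffices to check (3.1) at $\overline{\mathbf Q}_p$-points. Replacing the $f_i$ by powers preserves the definition. No condition is imposed on the dimensions of their zero loci.

### 3.2 The Hodge–Tate Model

We need the following special case of [Wit, Theorem 1.2].

**Theorem 3.2** (Witaszek). *A line bundle on a proper $R$-scheme is semiample if its restrictions to the generic and special fibers are semiample.*

The next proposition contains Theorem 1.1.

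**Proposition 3.3.** *There is a Hecke model $(\mathcal X^{\rm HT},\mathcal L)$ whose norm is the Hodge–Tate norm. It carries sections $A_1,\dots,A_q$ which generate $\mathcal L$ and satisfy $\|[g]^*A_j-[1]^*A_j\|\le|\varpi|$ for all $g$. In particular they form a Hasse sequence.*

*Proof.* All norms in this proof are Hodge–Tate norms.

*Step 1: Dickson invariants.* Let $q$ be the order of $\mathbb T_x/p$, and let $t$ run through a set of representatives of this group. For $1\le j\le q$, let $D_j(x)\in\omega_x^j$ be the $j$-th elementary symmetric function of the elements ${\rm HT}(t)$.

Then $\|D_j\|\le1$. Up to an error of norm at most $|p|$, the element $D_j(x)$ is independent of the representatives and is Hecke invariant. Some ${\rm HT}(t)$ has norm one, so the polynomial $\prod_t(T+{\rm HT}(t))$ does not reduce to $T^q$. Thus $\max_j\|D_j\|=1$ everywhere.

*Step 2: Local approximation.* Cover the rigid space $S^{\rm tor}$ by finitely many affinoids $U$ which have a toric chart and on which $\omega$ is trivial. By [DLLZ2, §§5.3, 5.4, 6.1], there is a tower of finite Kummer étale Galois covers $U_i\to U$ with these properties:

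- its limit $\widetilde U$ is log affinoid perfectoid and trivializes $\mathbb T$;
- $\bigcup_i\mathcal O(U_i)$ is dense in $\widehat{\mathcal O}(\widetilde U)$ for the supremum norm.

Finitely many sections ${\rm HT}(t)$ generate $\omega$ over $\widetilde U$. So the Hodge–Tate norm there is bounded above and below by constant multiples of the norm given by the trivialization.

Now $D_j$ is represented by a section over $\widetilde U$. Hence there is $b\in\omega^j(U_i)$, for some $i$, with $\|b-D_j\|\le|p|$ everywhere. The Galois conjugates of $b$ satisfy the same inequality, and their product is a section over $U$. After taking powers, we obtain one integer $N$, divisible by $1,\dots,q$, and sections
$$a_{j,U}\in\omega^N(U),\qquad\|a_{j,U}-D_j^{N/j}\|\le|p|. \tag{3.2}$$

*Step 3: A semiample model.* Subdivide each $U$ into the rational subsets on which a given $a_{j,U}$ is the largest. We may then assume that one of these sections, say $e_U$, has norm one throughout $U$.

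By blowing up and normalizing, choose a normal flat projective model $\mathcal Y$ of $S^{\rm tor}$ for which every $U$ is the generic fiber of an open formal subscheme. Since $\mathcal Y$ is normal and excellent, the functions on such a formal open are exactly the analytic functions bounded by one.

The ratios $e_U/e_{U'}$ are therefore units. They define a line bundle on the formal completion of $\mathcal Y$. By Grothendieck's existence theorem and GAGA, it comes from a line bundle $\mathcal M$ on $\mathcal Y$ extending $\omega^N$. The norm of $\mathcal M$ is the Hodge–Tate norm.

By (3.2), the $a_{j,U}$ glue modulo $\varpi$ to sections $\bar a_j$ which generate $\mathcal M$ on $\mathcal Y_\kappa$. On the generic fiber, $\mathcal M$ is pulled back from an ample line bundle on $S^{\min}$. By Theorem 3.2, $\mathcal M$ is semiample.

After replacing $N$ by a multiple, we obtain a morphism $\phi:\mathcal Y\to\mathcal X$ with $\phi_*\mathcal O_{\mathcal Y}=\mathcal O_{\mathcal X}$, and an ample $\mathcal L$ with $\phi^*\mathcal L=\mathcal M$. The scheme $\mathcal X$ is normal, flat and projective, with generic fiber $S^{\min}$. Thus $(\mathcal X,\mathcal L)$ is a Hecke model.

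*Step 4: Descent and lifting.* The map $\mathcal O_{\mathcal X_\kappa}\to\phi_*\mathcal O_{\mathcal Y_\kappa}$ is injective and finite. It induces a universal homeomorphism, because $\phi$ has geometrically connected fibers. So for $c$ large, its image contains all $p^c$-th powers [St, Tag 0CNF].

Thus $\bar a_j^{p^c}$ descends to $\mathcal X_\kappa$. Increasing $c$, Serre vanishing allows us to lift it to $A_j\in H^0(\mathcal X,\mathcal L^{p^c})$. These sections have no common zero, and
$$\|A_j-D_j^{Np^c/j}\|\le|\varpi|.$$
Their invariance modulo $\varpi$ follows from Step 1. Finally, replace $\mathcal L$ by $\mathcal L^{p^c}$. ∎

### 3.3 Models of Hodge Type

Let $\mathcal S/R$ be the minimal compactification of a Siegel moduli space, with polarization degree and neat level both prime to $p$. Let $\lambda$ be its ample Hodge bundle.

Boxer's Hasse invariants give the following [Box, Proposition 7.1.4]. There are reduced closed subschemes
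$$\mathcal S_\kappa=Z_1\supset Z_2\supset\dots\supset Z_{m+1}=\emptyset$$
and sections $\bar f_i$ of positive powers of $\lambda|_{Z_i}$, with zero set $Z_{i+1}$. For every $g$, the schemes $[g]^{-1}Z_i$ and $[1]^{-1}Z_i$ are equal, and $[g]^*\bar f_i=[1]^*\bar f_i$ on them.

Suppose that $(G,X)$ embeds in the Siegel datum and that $K$ is contained in the Siegel level. Then $S^{\min}\to\mathcal S_E$ is finite. The model in part 2 of Theorem 1.2 is the normalization $\mathcal X$ of $\mathcal S$ in $S^{\min}$, with $\mathcal L$ the pullback of $\lambda$. It is a Hecke model. By Zarhin's trick such an embedding exists for every $K_p$, once $K^p$ is small enough; see [Mad].

**Proposition 3.4.** *Both $\mathcal S$ and $\mathcal X$ have Hasse sequences.*

*Proof.* By Serre vanishing, a power of $\bar f_i$ lifts to a section $f_i$ on $\mathcal S$. The radical of $I_i$ is then the ideal $\mathcal I_i$ of $Z_i$. Choose $b$ with $\mathcal I_i^b\subset I_i$ for all $i$. The difference $[g]^*f_i-[1]^*f_i$ lies in the pullback of $\mathcal I_i$, so (3.1) holds with $\epsilon=1/b$.

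The Hecke correspondences of $S$ map to those of the Siegel variety. So the sequence pulls back to $\mathcal X$. ∎

Every prime to $p$ quasi-isogeny preserving polarizations gives a point of some Siegel Hecke correspondence. So (3.1) on $\mathcal S$ applies to any two points related by such a quasi-isogeny.

### 3.4 Models of Abelian Type

Let $(G_1,X_1)$ be of Hodge type, embedded in the Siegel datum of a symplectic space $\mathsf H$. Suppose that it has the same connected adjoint datum $(G^{\rm ad},X^+)$ as $(G,X)$. A lattice $\mathsf H_{\mathbf Z}$ which is self-dual at $p$ gives a family $J_z$ of polarized abelian varieties over $X^+$. For small arithmetic groups $\Gamma$, this family gives maps $\Gamma\backslash X^+\to\mathcal S(\mathbf C)$.

Choose an even integer $b>0$ which kills the center of $G_1^{\rm der}$. On the compact dual, $\lambda^b$ is then $G^{\rm ad}$-equivariant. It defines an automorphic line bundle $\omega$ on $S$, which is the last Hodge step of the irreducible representation that it generates in $(\wedge^{\dim\mathsf H/2}\mathsf H^\vee)^{\otimes b}$.

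Taking the norm of $\lambda^b$ from the finite covers $(\Gamma\backslash X^+)^{\min}$ shows that a power of $\omega^{\rm can}$ descends to an ample bundle on $S^{\min}$. After increasing $b$, the bundle $\omega$ is therefore positive.

**Definition 3.5.** A normal flat proper model $\mathcal X$ of $S^{\min}$ is *of abelian type* if the following hold.

1. For every $g$, its normalizations in $S_g$ along $[1]$ and $[g]$ agree.
2. Each prime to $p$ Hecke orbit of geometric components of $S$ contains a component, uniformized by $z\mapsto[z,h]$, with this property. For some lattice $\mathsf H_{\mathbf Z}$ and small $\Gamma$, the normalizations of $\mathcal X$ and $\mathcal S$ in $\Gamma\backslash X^+$ agree over a finite extension of $E$.

These conditions abstract the quotient construction of [Kis, KP], which is compactified in [Wu]. If different Hecke orbits use different symplectic spaces, one applies what follows to each orbit separately.

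The next lemma is a variant of the twisting construction of [Kis]. It uses four squares, as in Zarhin's trick, to keep the polarization fixed.

**Lemma 3.6.** *Fix $\mathsf H_{\mathbf Z}$. There is an open subgroup $\Omega\subset G^{\rm ad}(\mathbf Q_p)$ with the following property. For $\gamma\in G^{\rm ad}(\mathbf Q)^+\cap\Omega$ and $z\in X^+$, there is a prime to $p$ quasi-isogeny $J_z^4\to J_{\gamma z}^4$ preserving polarizations. Its effect on $\omega^4$ is that of $\gamma$, multiplied by an element of $1+p\overline{\mathbf Z}_p$.*

*Proof.* Let $L\subset{\rm End}(\mathsf H)$ be the commutative semisimple algebra spanned by the center of $G_1$. It is stable under the symplectic adjoint $*$. This involution is positive on $L$, because $L$ commutes with the complex structures in $X_1$. So the fixed algebra $F$ of $*$ is a product of totally real fields.

By Hilbert 90, $\gamma$ lifts to a rational point $u$ of $G_1\cdot{\rm Res}_{L/\mathbf Q}\mathbf G_m$. Put $\nu=u^*u\in F^\times$. Since $\gamma$ lifts to $G_1^{\rm der}(\mathbf R)$, we have $\nu=l^*l$ for some $l\in(L\otimes\mathbf R)^\times$. Thus $\nu$ is totally positive, and is a sum of four squares in $F$.

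Let $\mathsf D$ be the rational Hamilton quaternions, and write $\nu=w\bar w$ with $w\in\mathsf D\otimes F$. Then $\tilde\gamma=uw^{-1}$ is a symplectic automorphism of $\mathsf H\otimes\mathsf D=\mathsf H^4$. It takes the Hodge structure $z$ to $\gamma z$.

If $\Omega$ is small, $\gamma$ has a lift $\gamma_p\in G_1^{\rm der}(\mathbf Q_p)$ close to $1$. Multiplying $u$ by an element of $L^\times$, we can make $u$, and hence $\nu$, close to $1$ at $p$. Weak approximation on the quadric $w\bar w=\nu$ then allows us to take $w$ close to $1$. We may thus assume that $\tilde\gamma$ and $\gamma_p$ are congruent to $1$ modulo $p$ on $\mathsf H_{\mathbf Z}^4\otimes\mathbf Z_p$. In particular, $\tilde\gamma$ defines a prime to $p$ quasi-isogeny.

The element $\gamma_p$ acts on $\omega^4$ as $\gamma$ does. The element $\gamma_p^{-1}\tilde\gamma$ centralizes $G_1$, so it preserves the Hodge filtration. Its eigenvalues lie in $1+p\overline{\mathbf Z}_p$, and hence so does its eigenvalue on the Hodge line. ∎

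**Proposition 3.7.** *After enlarging $E$ and normalizing, a model of abelian type carries a line bundle which makes it a Hecke model with a Hasse sequence.*

*Proof.* We treat one Hecke orbit of components. The orbits can be combined afterwards by taking powers and appending zero sections.

Let $\Delta$ be the image of $G(\mathbf Q)_+\cap h_pK_ph_p^{-1}$ in $G^{\rm ad}(\mathbf Q)^+$. The components in the orbit are quotients $\Gamma_a\backslash X^+$ with $\Gamma_a\subset\Delta$, uniformized by $z\mapsto[z,hg_a]$ with $g_a\in G(\mathbf A^{\infty,p})$. The Hecke correspondences join $z$ to the points $\delta z$ for $\delta\in\Delta$, and they act on $\omega$ through $\delta$.

The group $\Delta$ is relatively compact in $G^{\rm ad}(\mathbf Q_p)$. So there is a finite decomposition $\Delta=\coprod_{j=1}^t(\Delta\cap\Omega)\delta_j$. Put
$$\mathbf J_z=\prod_{j=1}^tJ_{\delta_jz}^4 .$$
The $\delta_j$ identify the $b$-th power of its Hodge line with $\omega_z^{4t}$.

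For $\delta\in\Delta$, write $\delta_j\delta=\gamma_j\delta_{\sigma(j)}$ with $\gamma_j\in\Delta\cap\Omega$. Lemma 3.6 gives a polarized prime to $p$ quasi-isogeny $\mathbf J_z\to\mathbf J_{\delta z}$. It acts on $\omega^{4t}$ as $\delta$, up to a factor in $1+p\overline{\mathbf Z}_p$.

Choose a small $\Gamma\subset\bigcap_a\Gamma_a$, and enlarge $E$ so that the finitely many maps below are defined over it. Let $\mathcal X'$ be the normalization of $\mathcal X$ in $\Gamma\backslash X^+$. By condition 1 of Definition 3.5, it does not depend on $a$. By conditions 1 and 2, each map $z\mapsto J_{\delta_jz}$ extends to a finite map $\mathcal X'\to\mathcal S$.

Taking products of abelian varieties extends to minimal compactifications, compatibly with Hodge bundles. So $z\mapsto\mathbf J_z$ extends to a finite map from $\mathcal X'$ to a larger Siegel model. Pulling back, Proposition 3.4 gives an ample $\mathcal L'$ extending $\omega^{4t}$, and sections $f_i'$ of its powers. The norm of $\mathcal L'$ is $\Delta$-invariant, and with the evident notation
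$$\rho'_{m+1}=1,\qquad\|\delta^*f_i'-f_i'\|\le(\rho_i')^\epsilon\quad(\delta\in\Delta).$$

Take the norms of $\mathcal L'$ and of the $f_i'$ along the finite map from $\mathcal X'$ to each component of $\mathcal X$, and raise them to suitable powers. We obtain an ample $\mathcal L$ with Hecke invariant norm, and sections $f_i$. Over each component, $f_i$ is a product of $n$ translates of $f_i'$ by elements of $\Delta$, for one fixed $n$.

Every $\Delta$-translate of $f_i$, from any component, is therefore within $(\rho'_i)^\epsilon$ of $(f_i')^n$. In particular
$$\|f_i'\|^n\le\max\big(\|f_i\|,(\rho_i')^\epsilon\big).$$
By induction on $i$ we get $\rho_i'\le\rho_i^{\epsilon_i}$, with constants $\epsilon_i>0$. This gives both $\rho_{m+1}=1$ and (3.1). ∎

## 4. Construction of Congruences

By Propositions 3.3, 3.4 and 3.7, Theorem 1.2 is a consequence of the following result, which we prove in this section.

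**Theorem 4.1.** *Let $(\mathcal X,\mathcal L)$ be a Hecke model with a Hasse sequence. Let $\mathcal V$ be a lattice in $V^\star$, and let $\mathcal F$ be a Hecke subquotient of $\mathcal V/p^r$. There is a complex $P^\bullet$ of finite Hecke modules in degrees $0,\dots,d$ such that:*

1. *$P^\bullet\simeq R\Gamma(\mathcal X,\mathcal F)$ in $D(R)$, compatibly with every $T_g$;*
2. *$\bigoplus_jP^j$ is a subquotient of $H^0(\mathcal X,\mathcal V(k))$ for all large $k$ in some arithmetic progression.*

### 4.1 Preliminaries

Suppose that $|x|,|y|\le1$, that $|x-y|\le\theta$, and that $|p|\le\theta\le1$. The binomial theorem and induction give
$$|x^{p^c}-y^{p^c}|\le\theta^{c+1}. \tag{4.1}$$

The following lemma turns this inequality into a congruence of sheaf maps, uniformly in $g$.

**Lemma 4.2.** *Fix $i$ and $a$. For $c$ large, put $\eta_g=[g]^*f_i^{p^c}-[1]^*f_i^{p^c}$. Then for every $g$,*
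$$c_g(\eta_g\cdot[g]^*\mathcal V)\subset I_i^a\,\mathcal V(p^c\deg f_i).$$

*Proof.* It suffices to work on each member of a finite cover by connected affine opens ${\rm Spec}\,B$ which trivialize $\mathcal L$. Write $[1]^{-1}({\rm Spec}\,B)={\rm Spec}\,B_g$. Choose an injection $\iota:V^{\rm can}(B[1/p])\to B[1/p]^n$, where $n$ is the rank of $V$.

A section $v$ of $[g]^*\mathcal V$ over ${\rm Spec}\,B_g$ gives a rational section of $[1]^*V$. Hence it gives a vector $\iota(v)$ of rational functions, and $\iota(c_gv)={\rm tr}_{B_g/B}\,\iota(v)$.

We claim that, after scaling $\iota$ by a power of $p$ independent of $g$, we always have $\iota(v)\in B_g^n$. As $B_g$ is normal, it is enough to check this at primes of height one.

- At a prime not containing $p$, the toroidal and minimal compactifications agree. The claim then follows from $[g]^*V^{\rm can}\simeq[1]^*V^{\rm can}$.
- A prime containing $p$ maps to one of the finitely many points $\xi$ under each of $[1]$ and $[g]$. Fix a Hecke invariant norm on $V$. Over these points, the sections of $\mathcal V$ have bounded norm and $\iota$ is a bounded linear map. Both bounds are independent of $g$.

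This proves the claim. Taking $g=1$ shows in particular that $\iota(\mathcal V(B))\subset B^n$.

By (3.1) and (4.1), the coordinates of $\iota(c_g(\eta_gv))$ are now bounded by $\rho_i^{\epsilon(c+1)}$ at every point of $S$ which specializes into ${\rm Spec}\,B$. Since $\varpi\in I_i$, each Rees valuation of $I_i$ comes from such a point. The coordinates therefore lie in the integral closure of $I_i^b$, where $b=\lfloor\epsilon(c+1)\rfloor$.

The ring $B$ is an excellent domain. By Rees's theorem, this integral closure lies in $I_i^{b-b_0}$, with $b_0$ independent of $b$ [HS, Chapters 9 and 10]. The Artin–Rees lemma for $\iota(\mathcal V(B))\subset B^n$ finishes the proof. ∎

Call a Hecke sheaf *admissible* if it is killed by a power of $p$ and is a subquotient of a finite direct sum of twists of $\mathcal V$.

**Corollary 4.3.** *If an admissible $\mathcal G$ is killed by a power of $I_i$, then multiplication by $f_i^{p^c}$ on $\mathcal G$ is a morphism of Hecke sheaves for $c$ large.*

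*Proof.* Write $\mathcal G=\mathcal V_1/\mathcal V_2$, with $\mathcal V_2\subset\mathcal V_1$ inside a sum $\mathcal V'$ of twists of $\mathcal V$. By Artin–Rees, $I_i^a\mathcal V'\cap\mathcal V_1\subset\mathcal V_2$ for some $a$.

The failure of multiplication by $f_i^{p^c}$ to commute with $c_g$ is the map $v\mapsto c_g(\eta_gv)$. By Lemma 4.2, this map sends $[g]^*\mathcal V_1$ into a twist of $I_i^a\mathcal V'\cap\mathcal V_1$. So it vanishes on $\mathcal G$. ∎

### 4.2 The Inductive Step

**Proposition 4.4.** *Let $\mathcal G$ be admissible. There are Hecke quotients $\mathcal G_1,\dots,\mathcal G_m$ of $\mathcal G$ and an integer $N>0$ such that, for each positive multiple $k$ of $N$, there is an injection of Hecke sheaves*
$$\mathcal G\hookrightarrow\bigoplus_{i=1}^m\mathcal G_i(k).$$

*Proof.* Put $\mathcal G_1=\mathcal G$. Suppose that $\mathcal G_i$ has been defined and is killed by a power of $I_i$. By Corollary 4.3, some power $h_i$ of $f_i$ acts on it as a morphism of Hecke sheaves. Passing to a further power, we may assume that $\ker h_i=\ker h_i^2$ on $\mathcal G_i$.

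Let $\mathcal G_{i+1}=\mathcal G_i/h_i\mathcal G_i$. This is a Hecke sheaf killed by a power of $I_{i+1}$. In particular $\mathcal G_{m+1}=0$.

Let $N$ be a common multiple of the degrees of the $h_i$, and send $x$ to $(h_i^{k/\deg h_i}x)_i$. Suppose that $x$ lies in the kernel and vanishes in $\mathcal G_{i+1}$. Locally, its image in $\mathcal G_i$ is of the form $h_iy$, and it is killed by a power of $h_i$. Since $\ker h_i=\ker h_i^2$, we get $h_iy=0$. Descending induction on $i$ gives $x=0$. ∎

**Proposition 4.5.** *There is a complex $P^\bullet$ satisfying part 1 of Theorem 4.1 such that $\bigoplus_jP^j$ is a subquotient of $H^0(\mathcal X,\mathcal V(k))^{\oplus n}$ for some $k$ and $n$.*

*Proof.* Let $N_0$ and $\mathcal F_1,\dots,\mathcal F_m$ be given by Proposition 4.4 for $\mathcal F$. Put $\mathcal Q^0=\mathcal F$ and $k_{-1}=0$.

Suppose that $\mathcal Q^j$ is a Hecke quotient of $\mathcal F(k_{j-1})^{\oplus m^j}$. Proposition 4.4 gives an embedding
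$$\mathcal Q^j\hookrightarrow\mathcal P^j=\bigoplus_i\mathcal Q^j_i(k_j-k_{j-1}),$$
where $k_j$ can be taken to be an arbitrarily large multiple of $N_0$. The sheaf $\mathcal P^j$ is a quotient of $\mathcal F(k_j)^{\oplus m^{j+1}}$. By Serre vanishing, we can choose $k_j$ so that $\mathcal P^j$ has no higher cohomology and this quotient map is surjective on $H^0$. Set $\mathcal Q^{j+1}=\mathcal P^j/\mathcal Q^j$.

We obtain an acyclic resolution $\mathcal F\to\mathcal P^\bullet$ by Hecke sheaves. The isomorphisms
$$R\Gamma(\mathcal X,\mathcal F)\to R\Gamma(\mathcal X,\mathcal P^\bullet)\leftarrow H^0(\mathcal X,\mathcal P^\bullet)$$
commute with each $T_g$, by naturality. The support of $\mathcal F$ has dimension at most $d$. So we may take $P^\bullet=\tau_{\le d}H^0(\mathcal X,\mathcal P^\bullet)$.

Each $P^j$ is a subquotient of a sum of copies of $H^0(\mathcal X,\mathcal F(k_j))$. If $k>k_d$ is a multiple of $N_0$, Proposition 4.4 embeds the latter module in $\bigoplus_iH^0(\mathcal X,\mathcal F_i(k))$. Each $\mathcal F_i$ is a Hecke subquotient of $\mathcal V$. By Serre vanishing, $H^0(\mathcal X,\mathcal F_i(k))$ is therefore a subquotient of $H^0(\mathcal X,\mathcal V(k))$ for $k$ large. ∎

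### 4.3 Removing Multiplicities

Any two Hecke stable lattices in a finite dimensional $E$-vector space have the same subquotients, since each contains a multiple of the other. The next statement therefore does not depend on the model, and we may prove it on $\mathcal X^{\rm HT}$.

**Proposition 4.6.** *Let $Q$ be a finite subquotient of $M^{\oplus n}$, where $M$ is a Hecke stable lattice in $H^0(S^{\min},V^\star\otimes\omega^a)$. There is $N'>0$ such that, for all large $t$, the module $Q$ is a subquotient of every Hecke stable lattice in $H^0(S^{\min},V^\star\otimes\omega^{a+tN'})$.*

*Proof.* Work on $\mathcal X^{\rm HT}$. Let $\mathcal V'$ be the lattice in $V^\star\otimes\omega^a$ given by Lemma 2.4, and put $M_l=H^0(\mathcal X^{\rm HT},\mathcal V'(l))$. Then $Q$ is a subquotient of $(M_0/\varpi^s)^{\oplus n}$ for some $s$. By the definition of $\mathcal V'$, we have injections
$$M_l/\varpi\hookrightarrow\bigoplus_\xi\Lambda_\xi(l)/\varpi. \tag{4.2}$$

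The $A_j$ define a finite map from $\mathcal X^{\rm HT}_\kappa$ to a projective space. By graded prime avoidance, choose a homogeneous polynomial $v$ in the $A_j$, over $R$ and of positive degree, which is nonzero at each $\xi$. Then choose a second one, $u$, which is nonzero at the generic points of the zero locus of $v$ on each irreducible component. Taking powers, we may assume that $u$ and $v$ are sections of the same $\mathcal L^N$.

Each irreducible component has dimension $d\ge1$, so $z=u/v$ has a pole on it. Hence $z$ is transcendental over $\kappa$ at each $\xi$. It follows that $\bigoplus_\xi\Lambda_\xi/\varpi$ is a vector space over $\kappa(z)$. Replacing $u$ and $v$ by their $p^s$-th powers, we may assume by (4.1) that they are Hecke invariant modulo $\varpi^s$.

The finite set $M_0/\varpi$ generates a free $\kappa[z]$-submodule of $\bigoplus_\xi\Lambda_\xi/\varpi$. Fix a basis of this submodule. Choose $b$ greater than the degrees of all the coordinates of all elements of $M_0/\varpi$. For $t\ge bn$, consider the map
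$$M_0^{\oplus n}\to M_{tN},\qquad(x_0,\dots,x_{n-1})\mapsto\sum_{i=0}^{n-1}u^{bi}v^{t-bi}x_i .$$

Under (4.2), its reduction modulo $\varpi$ is $v^t\sum_iz^{bi}x_i$. This is injective by the choice of $b$. As the source and target are free over $R$, the map is also injective modulo $\varpi^s$. Modulo $\varpi^s$ it commutes with every $T_g$, by the invariance of $u$ and $v$.

Thus $Q$ is a subquotient of $M_{tN}$. We take $N'$ to be the integer for which $\mathcal L^N$ extends $\omega^{N'}$. ∎

### 4.4 Completing the Proof

*Proof of Theorem 4.1.* Take $P^\bullet$ and $k$ from Proposition 4.5, and recall that $\mathcal L$ extends $\omega^e$. Apply Proposition 4.6 to $Q=\bigoplus_jP^j$ with $a=ek$, letting $t$ run over multiples of $e$. We find that $Q$ is a subquotient of $H^0(\mathcal X,\mathcal V(k+t'N'))$ for all large $t'$. ∎

*Proof of Corollary 1.3.* Take $\mathcal X=\mathcal X^{\rm HT}$, and let $\mathcal V$ be the lattice in $V^{\rm sub}$ given by Lemma 2.4. In characteristic zero, $R^i\pi_*V^{\rm sub}=0$ for all $i>0$, for every Shimura variety [Lan, §4.2]. Hence the torsion free quotient $\Lambda$ of $H^n(\mathcal X,\mathcal V)$ is a Hecke stable lattice in $H^n(S^{\rm tor},V^{\rm sub})$.

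The module $\Lambda/p^r$ is a quotient of $H^n(\mathcal X,\mathcal V)/p^r$, which embeds in $H^n(\mathcal X,\mathcal V/p^r)$. Now apply Theorem 4.1. ∎
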